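\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Md}{\mathcal{M}^\delta}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\di}{\mathfrak{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\grt}{\mathfrak{grt}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\MT}{\mathsf{MT}(\Z)}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

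\title{Brown's moduli spaces and the motive of multiple zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The integrals of regular forms over the associahedron in Brown's moduli space $\Md_{0,n}$ are periods of a single mixed Tate motive, the top cohomology of $\Md_{0,n}$ relative to its boundary. We determine this motive for every $n$. Up to a pure direct summand of top weight, it is the motive formed by the motivic multiple zeta values of weight at most $n-3$. The proof rests on a stability theorem for the relative cohomology in all degrees, which comes from a basis of the homology operad of these spaces. We combine it with the purity theorem of Dupont--Vallette and Alm--Petersen and with the recent proof of the Deligne--Drinfeld conjecture. It follows that every motivic linear relation between these integrals is one application of Stokes's formula.
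\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Brown's moduli space $\Md_{0,n}$ is a smooth affine variety of dimension $n-3$. It contains a compact associahedron whose boundary lies on the divisor $\partial\Md_{0,n}=\Md_{0,n}\setminus\M_{0,n}$. The integrals of regular forms over this associahedron are periods of
$$M_n:=H^{n-3}(\Md_{0,n},\partial\Md_{0,n})\ ,$$
which is a mixed Tate motive over $\Z$ by the work of Goncharov and Manin~\cite{GM}. Brown~\cite{Br09} proved that they are $\Q$-linear combinations of multiple zeta values of weight at most $n-3$. They include the linear forms of the classical irrationality proofs for zeta values, and for this reason one would like to know the weight-graded pieces of such relative cohomology groups; see~\cite{Br16,Du}.

\smallskip

The absolute cohomology is understood. Dupont and Vallette~\cite{DV} and, independently, Alm and Petersen~\cite{AP} showed that $H^k(\Md_{0,n})$ is pure Tate of weight $2k$. In particular, the top graded piece of $M_n$ has dimension
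$$\beta_n:=\dim H^{n-3}(\Md_{0,n})=1,\ 0,\ 1,\ 4,\ 22,\ 144,\ 1089,\ \ldots\qquad(n=3,4,\ldots)\ .$$
The lower pieces are the homology groups of complexes built from all the boundary strata, whose size grows factorially. To our knowledge they had not been determined.

\smallskip

The answer is very small. Let $\cH=\bigoplus_w\cH_w$ be the algebra of motivic multiple zeta values. By Brown's theorem~\cite{Br12}, the dimension of $\cH_w$ is Zagier's number $d_w$, defined by $\sum d_wt^w=1/(1-t^2-t^3)$. The subspace $\cH_{\leq r}$ is a representation of the motivic Galois group, so it is the de Rham realization of a motive $\mathbf{H}_{\leq r}$.

\begin{thma}
For every $n\geq 3$, there is an isomorphism of mixed Tate motives over $\Z$
$$H^{n-3}(\Md_{0,n},\partial\Md_{0,n})\;\cong\;\mathbf{H}_{\leq n-3}\oplus\Q(3-n)^{\oplus(\beta_n-d_{n-3})}\ ,$$
whose first component is motivic integration over the associahedron. In particular, $\dim\gr^W_{2w}M_n=d_w$ for all $w\leq n-4$.
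\end{thma}

For instance, the graded pieces of $M_9$ have dimensions $1,0,1,1,1,2,1089$. We draw two consequences:
\begin{enumerate}[--]
\item a regular top form on $\Md_{0,n}$ has motivic period zero if and only if it extends to a closed form on $\Md_{0,n+1}$ which vanishes on all the other boundary divisors (Corollary~\ref{corostokes});
\item the period conjecture for multiple zeta values is equivalent to a statement about primitives of exact forms on $\Md_{0,n}$ (Corollary~\ref{coroperiod}).
\end{enumerate}

The independence of $n$ in Theorem A persists in every cohomological degree. Some boundary divisors of $\Md_{0,n+1}$ are copies of $\Md_{0,n}$. We call \emph{horn} the union of all the boundary divisors except one of these.

\begin{thmb}
For every horn $\Lambda\subset\Md_{0,n+1}$ and every $k$, the group $H^k(\Md_{0,n+1},\Lambda)$ embeds into $H^k(\Md_{0,n+1})$, and is thus pure Tate of weight $2k$. The coboundary map
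$$\gr^W_{2w}H^k(\Md_{0,n},\partial\Md_{0,n})\longrightarrow\gr^W_{2w}H^{k+1}(\Md_{0,n+1},\partial\Md_{0,n+1})$$
is bijective for $w<k$ and surjective for $w=k$.
\end{thmb}

We deduce Theorem B from a basis of the nonsymmetric operad formed by the homology of Brown's moduli spaces. In the limit $n\to\infty$, this operad structure turns the motives $M_n$ into a commutative algebra. Using the residual filtration of~\cite{DV}, we bound the number of its generators by the number of solutions of the linear pentagon equation. These solutions are counted by Furusho's theorem~\cite{Fu} and by the Deligne--Drinfeld conjecture, proved in 2026~\cite{OA,Wi}. This last result enters only in Theorem~\ref{thmupper}, and Theorem B does not depend on it.

\smallskip

Relations between the periods of $\Md_{0,n}$ have been studied before. Brown, Carr and Schneps~\cite{BCS} conjectured that dihedral symmetries and product maps generate all of them. Alm~\cite{Al} used the Stokes relations between logarithmic forms to construct an $A_\infty$-structure on Batalin--Vilkovisky algebras. Ayoub~\cite{Ay} reformulated the general period conjecture in terms of Stokes's formula alone, with no bound on the number of auxiliary variables; Corollary~\ref{corostokes} needs just one.

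\subsection*{Layout} Section~1 constructs the basis of the homology operad. Section~2 proves Theorem B and describes the relative cohomology in all degrees. Section~3 gives the upper bound on the graded pieces of $M_n$. Section~4 gives the lower bound, Theorem A and its corollaries.

\subsection*{Conventions} (Co)homology has rational coefficients. We abbreviate $H^k(X,\partial X)$ to $H^k(X,\partial)$. A subscript $w$ on a cohomology group stands for $\gr^W_{2w}$, and on a homology group for the dual space. Operads are nonsymmetric, and trees are planar and rooted.

\section{A basis for the homology operad of Brown's moduli spaces}

In this section, we use the maps that forget marked points to select generators for the homology of Brown's moduli spaces. We then show that a simple family of trees in these generators is a basis.

\subsection{Gluing maps and forgetful maps}

For $a\geq 2$, we write $X(a):=\Md_{0,a+1}$, and we let $X(1)$ be a point. Thus $X(a)\subset\Mbar_{0,a+1}$ consists of the stable curves whose dual tree is planar, with root $0$ and leaves $1,\ldots,a$ in this order. It is smooth, connected and affine of dimension $a-2$, with a simple normal crossing boundary~\cite[Theorem 2.21]{Br09}. The space $X(2)$ is a point and $X(3)$ is the affine line.

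The marked points are the sides of a polygon with vertices $0,\ldots,a$, the vertex $p$ lying between the sides $p$ and $p+1$ (modulo $a+1$). A chord $c=\{p<q\}$ defines the boundary divisor $X_c$ on which the points $p+1,\ldots,q$ come together. Crossing chords define disjoint divisors. For a dissection $\di$, that is a set of non-crossing chords, $X_\di:=\bigcap_{c\in\di}X_c$ is the product of the Brown moduli spaces of the sub-polygons. The inclusions of the boundary divisors
$$\circ_i:X(a)\times X(b)\to X(a+b-1)$$
make $X$ an operad.

\begin{defi}[Ears]
Let $a\geq 3$. The \emph{ear} at the vertex $p$ is the chord joining the two neighbours of $p$. Its divisor is a copy of $X(a-1)$, whose inclusion is denoted by $\epsilon^p:X(a-1)\to X(a)$.
\end{defi}

For a non-empty set $S$ of leaves, forgetting the other leaves defines a map $f_S:X(a)\to X(|S|)$. On a curve glued along a tree, $f_S$ acts as follows: at each vertex one forgets the inputs that have no element of $S$ above them, and one glues the resulting curves.

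\subsection{The generators}

Let $P(a):=H_\bullet(X(a))$, and let $m\in P(2)$ be the class of the point. The graded operad $P$ satisfies
\begin{equation}\label{eqass}
m\circ_2m=m\circ_1m\ ,
\end{equation}
and its part of degree zero is generated by $m$. Let $P_+$ be the part of positive degree, so that $P_+(a)=0$ for $a\leq 3$. For $x\in P(a)$, we have
$$\epsilon^0x=m\circ_2x\ ,\qquad\epsilon^px=x\circ_pm\quad(1\leq p\leq a)\ ,\qquad\epsilon^{a+1}x=m\circ_1x\ .$$
As for any operad with multiplication~\cite{MS}, these maps are the cofaces of a cosimplicial vector space $P_+$, whose codegeneracies forget one input.

Let $D\subset P_+$ be spanned by the elements $x\circ_iy$ with $x,y\in P_+$. It is stable under cofaces and codegeneracies. It contains every composite in which at least two factors have positive degree. We set $Q:=P_+/D$.

\begin{defi}[The complex of generators]
Let $N(a)=\bigoplus_wN_w(a)\subset Q(a)$ be the intersection of the kernels of the codegeneracies, where $w$ is the homological degree. It is a cochain complex with respect to $a$, with differential $\mathrm{b}=\sum_p(-1)^p\epsilon^p$.
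\end{defi}

The Dold--Kan decomposition reads
\begin{equation}\label{eqDK}
Q(a)=N(a)\oplus\sum_{p=1}^a\epsilon^pQ(a-1)\ .
\end{equation}
We denote by $\pi:P(a)\to N(a)$ the resulting projection, extended by zero in degree zero. We fix a homogeneous basis of each $N(a)$ and lift it to $P_+(a)$. The lifts are called \emph{generators}; the element $m$ is not counted among them. They have arity at least $4$, and forgetting an input of a generator gives an element of $D$.

By (\ref{eqDK}) and induction on the arity, $m$ and the generators generate the operad $P$. Since $\mathrm{b}$ preserves $N$, every generator $x$ of arity $j$ satisfies a relation
\begin{equation}\label{eqrel}
m\circ_2x=\pm\,m\circ_1x+\sum_{i=1}^j\pm\,x\circ_im+y+y'\ ,
\end{equation}
where $y$ is a linear combination of generators and $y'\in D$.

\subsection{Normal monomials}

\begin{defi}[Normal monomials]
A \emph{monomial} is a tree whose vertices are labeled by $m$ or by generators. An internal edge is \emph{bad} if it is the second input of a vertex labeled by $m$, and \emph{good} otherwise. A monomial is \emph{normal} if it has no bad edge.
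\end{defi}

Let $T$ be a monomial with leaves $1,\ldots,a$. For a vertex $v$, we take the rightmost leaf above each input of $v$, and we call $S_v$ the set of these leaves. Let $g$ be the number of generator vertices and $\mu$ the number of vertices labeled by $m$. Let $h$ (resp.\ $h'$) be the sum of the integers $\sum_{s\in S_v}s$ over the generator vertices (resp.\ the vertices labeled by $m$). The \emph{size} of $T$ is the quadruple
$$(-g,\mu,h,h')\ .$$
Sizes are ordered lexicographically, and they take finitely many values in each arity.

\begin{lem}\label{lemrewrite}
Applying (\ref{eqass}) or (\ref{eqrel}) at a bad edge turns a monomial into a linear combination of monomials of smaller size.
\end{lem}

\begin{proof}
The term $y'$ increases $g$. The term $y$ preserves $g$ and decreases $\mu$. The other terms preserve $g$ and $\mu$, and change $S_v$ only at the two vertices involved. Let $s_0<\cdots<s_j$ be the rightmost leaves above the inputs of this pair of vertices. In $m\circ_2x$, the two sets are $\{s_1,\ldots,s_j\}$ for $x$ and $\{s_0,s_j\}$ for $m$. In $m\circ_1x$, and in $x\circ_im$ for $i\geq 2$, the set of $x$ omits some $s_l$ with $l>0$ instead of $s_0$, so $h$ decreases. In $x\circ_1m$, the set of $x$ is unchanged and that of $m$ becomes $\{s_0,s_1\}$, so $h'$ decreases. Finally, (\ref{eqass}) preserves $h$ and lowers $h'$ by $s_2-s_1$.
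\end{proof}

The \emph{shape} of a monomial is its underlying tree. It determines the vertices labeled by $m$, which are the binary ones, and hence the size.

\begin{lem}\label{lemshape}
In a normal monomial of given arity, the sets $S_v$ of the generator vertices are distinct, and their collection determines the shape.
\end{lem}

\begin{proof}
If there is no generator vertex, the tree is the left comb. Otherwise, there is a generator vertex $v$ below all the others, and below $v$ there is only a left comb, which appends leaves on the right. The maximum of $S_v$ is the largest leaf occurring in the collection. Any other set containing this leaf belongs to a vertex above the last input of $v$, so it has a larger minimum than $S_v$. This identifies $S_v$. In turn, $S_v$ determines the comb and the intervals of leaves above the inputs of $v$. Each remaining set lies in one of these intervals, and we conclude by induction.
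\end{proof}

\begin{thm}\label{thmbasis}
The normal monomials of arity $a$ form a basis of $P(a)$.
\end{thm}

\begin{proof}
They span by Lemma~\ref{lemrewrite}. There is only one in degree zero, so it remains to prove independence in positive degree. For a normal shape $\tau$ of size $(-g,\mu,h,h')$ with $g\geq 1$, we define
$$\Phi_\tau:P(a)\longrightarrow\bigotimes_vP(|S_v|)\xrightarrow{\ \otimes\pi\ }\bigotimes_vN(|S_v|)\ .$$
Here $v$ runs over the generator vertices of $\tau$, and the first arrow is induced by the product of the maps $f_{S_v}$.

Let $T$ be a normal monomial of size $(-g_1,\mu_1,h_1,h_1')$. Assume that $(-g_1,\mu_1,h_1)\leq(-g,\mu,h)$ and $\Phi_\tau(T)\neq 0$. We claim that $T$ has shape $\tau$ and that $\Phi_\tau(T)$ is, up to sign, the tensor product of its generator labels.

To compute the first arrow on $T$, one distributes each label over the $g$ tensor factors by the diagonal map, and then forgets and composes in each factor. In every resulting term, each of the $g_1\geq g$ generators contributes a class of positive degree to at least one factor. On the other hand, $\pi$ kills a factor unless exactly one generator contributes a class of positive degree to it. So $g_1=g$, and a surviving term is given by a bijection $v\mapsto v_1$ between the generator vertices of $\tau$ and those of $T$. Its factor $v$ is obtained from the label of $v_1$ by forgetting the inputs with no element of $S_v$ above them, and composing with copies of $m$.

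If an input is forgotten, this factor lies in $D$. Hence $S_v$ has an element above every input of $v_1$, and $|S_v|\geq|S_{v_1}|$. From
$$\mu+\sum_v(|S_v|-1)=a-1=\mu_1+\sum_v(|S_{v_1}|-1)$$
we get $\mu_1\geq\mu$. Therefore $\mu_1=\mu$, and $S_v$ has exactly one element above each input of $v_1$. Since $S_{v_1}$ consists of the rightmost choices, we get $h_1\geq h$. Therefore $h_1=h$, and $S_v=S_{v_1}$ for all $v$. By Lemma~\ref{lemshape}, $T$ has shape $\tau$ and the bijection is the identity. This proves the claim.

Given a non-trivial linear relation between normal monomials, choose a shape $\tau$ of maximal size occurring in it. Applying $\Phi_\tau$ gives a non-trivial relation between basis elements of $\bigotimes_vN(|S_v|)$, which is absurd.
\end{proof}

\begin{coro}\label{coroseries}
The series $F(x)=\sum_{a\geq1,\,w}\dim H_w(X(a))\,q^wx^a$ and $N(y)=\sum_{a,w}\dim N_w(a)\,q^wy^a$ are related by
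$$N(y)=y-(1+y)F^{-1}(y)\ ,$$
where $F^{-1}$ is the inverse for composition.
\end{coro}

\begin{proof}
Sorting the normal monomials by their root vertex gives $F=x+xF+N(F)$.
\end{proof}

\section{Horns and cohomological stability}

We now compute the homology of Brown's moduli spaces relative to a horn, and derive Theorem B. The method is the usual one for operads with a Poincar\'e--Birkhoff--Witt basis~\cite{Ho}.

\subsection{The homology relative to a horn}

For a set $E$ of chords, the inclusion--exclusion resolution of the union of their divisors gives a spectral sequence
\begin{equation}\label{eqss}
E^1_{p,w}=\bigoplus_{\di\subset E,\ |\di|=p}H_w(X_\di)\;\Longrightarrow\;H_{p+w}\Big(X(a),\bigcup_{c\in E}X_c\Big)\ .
\end{equation}
The sum runs over dissections, and the differential is the signed sum of the maps that remove one chord.

\begin{defi}[Horn]
Let $a\geq 3$ and let $e$ be an ear. The \emph{horn} $\Lambda_e\subset X(a)$ is the union of the divisors $X_c$ for $c\neq e$.
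\end{defi}

\begin{thm}\label{thmhorn}
Let $e$ be the ear at the vertex $0$. The map $P(a)\to H_\bullet(X(a),\Lambda_e)$ factors through $\pi$ and induces an isomorphism
$$N(a)\cong H_\bullet(X(a),\Lambda_e)\ .$$
\end{thm}

\begin{proof}
By Theorem~\ref{thmbasis} and the K\"unneth formula, $\bigoplus_\di H_\bullet(X_\di)$ has a basis of pairs $(T,\di)$, where $T$ is a monomial and $\di$ is a set of internal edges containing all the bad ones. Each internal edge is identified with the chord that cuts off the leaves above it. The chord $e$ cuts off the leaves $2,\ldots,a$. It is an edge of $T$ exactly when the root vertex is labeled by $m$ and has a leaf as first input, and it is then bad. So the first page of (\ref{eqss}) for the horn is spanned by the pairs for which $e$ is not an edge of $T$.

We filter this complex by the size of $T$. Removing a good edge from $\di$ leaves $T$ unchanged. Removing a bad edge gives pairs of smaller size, by Lemma~\ref{lemrewrite}. The associated graded complex is thus a direct sum over the monomials $T$, and the summand of $T$ is the augmented chain complex of the simplex on its good edges. It is acyclic unless $T$ has no good edge.

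If $T$ has at least one internal edge and all of them are bad, then its root vertex is labeled by $m$ and has a leaf as first input. Such monomials have been excluded. Only the monomials consisting of a single generator remain, and they lie in the column $p=0$. Hence the spectral sequence degenerates, and the generators map to a basis of $H_\bullet(X(a),\Lambda_e)$. Finally, the kernel of $\pi$ is spanned by classes supported on $\Lambda_e$.
\end{proof}

\subsection{Stability}

We recall the results of Dupont and Vallette on the absolute cohomology, also obtained in~\cite{AP}.

\begin{thm}[{\cite[Corollaries 4.17 and 4.18]{DV}}]\label{thmDV}
The group $H^k(X(a))$ is pure Tate of weight $2k$, and it embeds into $H^k(\M_{0,a+1})$.
\end{thm}

By (\ref{eqss}), the weights of $H^k(X(a),\partial)$ are therefore even and lie between $0$ and $2k$. In weight zero, we find the cohomology of the associahedron relative to its boundary, which is $\Q$ in degree $a-2$.

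\begin{proof}[Proof of Theorem B]
The dihedral group permutes the ears transitively. So the dual of Theorem~\ref{thmhorn} gives an injection $H^k(X(a),\Lambda_e)\hookrightarrow H^k(X(a))$ for every ear $e$, and Theorem~\ref{thmDV} gives purity. By excision, $H^\bullet(\partial X(a),\Lambda_e)\cong H^\bullet(X(a-1),\partial)$. We get an exact sequence of mixed Hodge structures
\begin{equation}\label{eqtriple}
H^k(X(a),\Lambda_e)\to H^k(X(a-1),\partial)\to H^{k+1}(X(a),\partial)\to H^{k+1}(X(a),\Lambda_e)\ .
\end{equation}
The outer terms are pure of weights $2k$ and $2k+2$, and the result follows.
\end{proof}

The same sequence computes all the graded pieces from the complex of generators.

\begin{thm}\label{thmall}
Let $w\geq 1$ and $p\geq 1$. There are isomorphisms
$$H_w(X(a),\partial)_w\cong N_w(a)/\mathrm{b}N_w(a-1)\qquad\text{and}\qquad H_{w+p}(X(a),\partial)_w\cong H^{a-p}(N_w,\mathrm{b})\ .$$
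\end{thm}

\begin{proof}
Set $L_p(a):=H_{w+p}(X(a),\partial)_w$. It vanishes for $p<0$ and for $a=2$. The long exact sequence dual to (\ref{eqtriple}) gives $L_p(a)\cong L_{p-1}(a-1)$ for $p\geq 2$, and an exact sequence
$$0\to L_1(a)\to L_0(a-1)\to N_w(a)\to L_0(a)\to 0\ .$$
The composite $N_w(a-1)\twoheadrightarrow L_0(a-1)\to N_w(a)$ is $\pi\circ\epsilon^0=\mathrm{b}$. Hence $L_0(a)$ is the cokernel of $\mathrm{b}$, and $L_1(a)\cong H^{a-1}(N_w)$.
\end{proof}

\section{The stable algebra and the pentagon equation}

From now on we focus on the top degree, and we write $M(a):=H^{a-2}(X(a),\partial)=M_{a+1}$. We show that the stable graded pieces of these motives form a commutative algebra, and we bound its space of indecomposables.

\subsection{The stable algebra}

Put the root at $\infty$. The interior of the associahedron is the space of real configurations $0=z_1<\cdots<z_a=1$, and we orient it by $dz_2\wedge\cdots\wedge dz_{a-1}$. This gives a class $\gamma\in H_{a-2}(X(a),\partial)$. The K\"unneth map, followed by the coboundary along a boundary divisor, defines morphisms
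$$\circ_i:M(a)\otimes M(b)\to M(a+b-1)\ .$$
The facets of the associahedron are products of associahedra, so we may fix the signs of these morphisms by requiring
$$\langle\gamma,x\circ_iy\rangle=\langle\gamma,x\rangle\langle\gamma,y\rangle\ .$$
Each operad axiom holds up to a sign, since coboundaries along two divisors anticommute. Evaluating on classes of weight zero shows that the sign is $+$.

We again write $m$ for the element $1\in M(2)=\Q$. It is associative, because $M(3)=\Q$. Composition with $m$ therefore defines maps $\delta^p:M(a)\to M(a+1)$, for $0\leq p\leq a+1$, which satisfy $\delta^q\delta^p=\delta^p\delta^{q-1}$ for $p<q$. Up to sign, they are the coboundaries along the ears.

The space $M(a)_w$ is zero for $a<w+2$, and $M(w+2)_w=H^w(X(w+2))$. By Theorem B, each map $\delta^p:M(a)_w\to M(a+1)_w$ is surjective for $a\geq w+2$ and bijective for $a\geq w+3$.

\begin{lem}
The map $\delta^p:M(a)_w\to M(a+1)_w$ does not depend on $p$.
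\end{lem}

\begin{proof}
For $a\geq w+3$, we use $\delta^{p+1}\delta^p=\delta^p\delta^p$ on $M(a-1)_w$ and cancel the surjective map on the right. For $a=w+2$, we use $\delta^{q+1}\delta^0=\delta^0\delta^q$. The two maps on the left are equal by the first case, and they are injective, so $\delta^0=\delta^q$.
\end{proof}

\begin{defi}[The stable algebra]
We denote this map by $\delta$, and we set $\cS_w:=\varinjlim_aM(a)_w$ and $\cS:=\bigoplus_w\cS_w$.
\end{defi}

Thus $\cS_w\cong M(a)_w$ for $a\geq w+3$, and $\cS_w$ is a quotient of $H^w(X(w+2))$. For $w\geq 1$, we consider the simplicial vector space $H^w(X(\bullet))$ dual to the degree $w$ part of $P_+$. Its faces are the restrictions $\epsilon_p:=(\epsilon^p)^*$. Its homology in degree $w+2$ is
$$I_w:=\mathrm{coker}\Big(\sum_p(-1)^p\epsilon_p:H^w(X(w+3))\to H^w(X(w+2))\Big)\ .$$

\begin{prop}\label{propalgebra}
All the compositions $\circ_i$ induce the same product on $\cS$. It is associative and commutative, with $\cS_0=\Q$. The space of indecomposables of degree $w\geq 1$ is a quotient of $I_w$.
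\end{prop}

\begin{proof}
We argue in the manner of Eckmann and Hilton. Writing $\delta y=y\circ_1m$, then $\delta x=m\circ_1x$, then $\delta x=m\circ_2x$, we find
$$\delta(x\circ_iy)=x\circ_i\delta y=\delta x\circ_iy=\delta x\circ_{i+1}y\ .$$
So the class of $x\circ_iy$ in $\cS$ depends neither on $i$ nor on the representatives of $x$ and $y$. The product is associative by the operad axioms, and $m$ is a unit. It is commutative because $(m\circ_1x)\circ_{a+1}y=(m\circ_2y)\circ_1x$ for $x$ of arity $a$.

Let $X=X(w+3)$. The strata of codimension two have dimension $w-1$, so $H^w(\partial X)_w=\bigoplus_cH^w(X_c)$. For $\eta\in H^w(X)$, the exact sequence of the pair shows that the coboundaries of the classes $\eta|_{X_c}$ add up to zero in $M(w+3)_w$. If $c$ is not an ear, then $X_c$ is a product of two affine varieties of positive dimensions whose sum is $w$. Its contribution is therefore decomposable in $\cS$.

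The ear at $p$ contributes the class of $\epsilon_p\eta$, times the incidence sign of its facet. These signs alternate with $p$. Indeed, the associahedron is a truncation of the simplex with barycentric coordinates $z_{p+1}-z_p$, for $1\leq p\leq w+2$, and the corresponding ears are the facets of that simplex. The two remaining ears truncate the first and the last vertex. They are parallel to the first and the last facet, with opposite outward normals. So $\sum_p(-1)^p\epsilon_p\eta$ is decomposable in $\cS$.
\end{proof}

\subsection{Adding residual chords}

To compute $I_w$, we embed $H^\bullet(X(a))$ into the cohomology of the space of $a$ framed points in the plane.

\begin{defi}[The framed Arnol'd algebra]
Let $B(a)$ be the graded commutative algebra generated in degree one by the symbols $\omega_{ij}=\omega_{ji}$, for $1\leq i,j\leq a$, with relations
$$\omega_{ij}\omega_{jk}+\omega_{jk}\omega_{ki}+\omega_{ki}\omega_{ij}=0\qquad\text{for distinct }i,j,k\ .$$
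We put $\omega_{ij}=0$ if an index equals $0$ or $a+1$.
\end{defi}

These algebras form a simplicial algebra. The face $\epsilon_p:B(a)\to B(a-1)$, for $0\leq p\leq a$, merges the indices $p$ and $p+1$, and the degeneracies skip one index. For two vertices $p<q$ of the polygon, we set
$$\alpha_{pq}:=\omega_{p+1,q}+\omega_{p,q+1}-\omega_{pq}-\omega_{p+1,q+1}\ .$$
The face $\epsilon_r$ kills $\alpha_{pq}$ if $r\in\{p,q\}$. Otherwise, it sends $\alpha_{pq}$ to the element attached to the same pair in the polygon with the vertex $r$ deleted.

For $i\neq j$, we view $\omega_{ij}$ as the class of $\frac{1}{2\pi i}d\log(z_i-z_j)$ on the configuration space of $\C$. If $c=\{p,q\}$ is a chord, then $\alpha_c=\frac{1}{2\pi i}d\log u_c$, where $u_c$ is Brown's equation of the divisor $X_c$. For $a\geq 2$, the configuration space is $\C\times\C^\times\times\M_{0,a+1}$. Hence $B(a)$ is the tensor product of $H^\bullet(\M_{0,a+1})$ and the exterior algebra on the elements $\alpha_{pq}$ attached to the $a+1$ sides.

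In a monomial in the $\alpha_{pq}$, a factor is \emph{residual} if no other factor crosses it. A side is always residual. Let $R_rB(a)$ be spanned by the monomials with at most $r$ residual factors. We use the following result, tensored with the exterior algebra on the sides.

\begin{thm}[{\cite[Theorem 4.10 and \S 4.7]{DV}}]\label{thmresidual}
For $a\geq 2$, we have $R_0B(a)=H^\bullet(X(a))$ and
$$\gr^R_rB(a)\cong\bigoplus_\di\ \bigotimes_\Pi H^\bullet(\Md_\Pi)\ .$$
Here $\di$ runs over the sets of $r$ non-crossing chords or sides, and $\Pi$ runs over the sub-polygons cut out by $\di$, with Brown moduli spaces $\Md_\Pi$. A tensor product of monomials without residual factor corresponds to the product of these monomials with $\prod_{c\in\di}\alpha_c$.
\end{thm}

\begin{prop}\label{propquasi}
For $w\geq 1$, the inclusion $H^w(X(\bullet))\subset B^w(\bullet)$ is a quasi-isomorphism of simplicial vector spaces.
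\end{prop}

\begin{proof}
On both sides, the degeneracies are pullbacks by forgetful maps. For the faces, recall that $u_{c'}=1$ on $X_c$ when $c'$ crosses $c$, and that the other functions $u_{c'}$, for $c'\neq c$, restrict to the functions of the same name~\cite[proof of Lemma 2.6]{Br09}. In the first case, write $u_{c'}=1+u_c\varphi$. One sees that the forms $\alpha_{c'}$ and $\alpha_c\wedge\alpha_{c'}$ are regular at the generic point of $X_c$ and restrict to zero there. So a monomial without residual factor is a regular form on $X(a)$. Its restriction to the ear at $p$ is zero if one of its chords ends at $p$, and is the same monomial otherwise. This agrees with the face of $B$.

The faces preserve the filtration $R$, so it remains to show that the complex $\gr^R_rB$ is acyclic for $r\geq 1$. On the summand of $\di$, the face $\epsilon_p$ vanishes if $p$ is an endpoint of an element of $\di$. Otherwise, it acts as a face on the factor of the unique sub-polygon containing $p$.

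Let $u<u'$ be the two smallest endpoints of $\di$. We filter the complex by the number of vertices that are not strictly between $u$ and $u'$. The graded differential only deletes the $\ell\geq 0$ vertices strictly between $u$ and $u'$. They lie in a single sub-polygon $\Pi$. When $\{u,u'\}\in\di$ and $\ell=0$, we regard $\Pi$ as a bigon with factor $\Q$; this also covers the case $a=1$.

Insert a new vertex just after $u$, and pull back along the map that forgets the new side of $\Pi$ starting at $u$. This operator is a section of the face at the new vertex, and it commutes with the faces at the $\ell$ old ones. Up to sign, it is a contracting homotopy.
\end{proof}

\begin{coro}\label{corovanish}
We have $N_w(a)=0$ for $a>2w$. Hence $H^k(\Md_{0,n},\partial)=0$ if $2k<n-1$ and $k\neq n-3$.
\end{coro}

\begin{proof}
For $a>2w$, every monomial of $B^w(a)$ in the $\omega_{ij}$ misses an index, so it is degenerate. Normalization is an exact functor, and the dual of $Q$ is a simplicial subspace of $B$. This gives the first claim. The second one follows from Theorem~\ref{thmall}.
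\end{proof}

\subsection{The upper bound}

Let $\ft(a)$ be the Lie algebra which is quadratic dual to $B(a)$. It is the product of the Drinfeld--Kohno Lie algebra, with generators $t_{ij}$ for $i\neq j$, and an abelian Lie algebra with generators $t_{ii}$. We grade it by giving weight one to the generators. These Lie algebras form a cosimplicial Lie algebra $\ft$.

In weight $w\geq 2$, the space $\ft(a)$ vanishes for $a\leq 2$, and $\ft(3)$ agrees with the free Lie algebra on $t_{12},t_{23}$. So the weight $w$ part of $H^3(\ft)$ is the space $\mathfrak{p}_w$ of Lie polynomials $\psi$ of degree $w$ which satisfy the pentagon equation
$$\psi(t_{23},t_{34})-\psi(t_{13}+t_{23},t_{34})+\psi(t_{12}+t_{13},t_{24}+t_{34})-\psi(t_{12},t_{23}+t_{24})+\psi(t_{12},t_{23})=0\ .$$
The following comparison is of a kind familiar from the study of spaces of long knots~\cite{ALTV}.

\begin{prop}\label{proppentagon}
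We have $I_1=0$, and $\dim I_w\leq\dim\mathfrak{p}_w$ for $w\geq 2$.
\end{prop}

\begin{proof}
A single factor $\alpha_c$ is residual, so $H^1(X(a))=0$ and $I_1=0$. By Proposition~\ref{propquasi}, the weight one part of $\ft$ is then acyclic. It follows that $H^j(\ft)=0$ for $j\leq 2$, in all weights.

Consider the double complex formed by the weight $w$ parts of the spaces $\bigwedge^k\ft(a)$, for $1\leq k\leq w$. It carries the Chevalley--Eilenberg and cosimplicial differentials, and its total degree is $a-k$. The algebra $B(a)$ is Koszul~\cite{Ko}. So the Chevalley--Eilenberg homology is concentrated in $k=w$, where it is dual to $B^w(a)$. By Proposition~\ref{propquasi}, the total cohomology in degree $2$ is dual to $I_w$.

On the other hand, $\bigwedge^k\ft$ is a direct summand of $\ft^{\otimes k}$. By the Eilenberg--Zilber theorem, its cohomology vanishes for $a<3k$, that is in total degree less than $2k$. So only $k=1$ and $a=3$ contribute in total degree $2$.
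\end{proof}

We now invoke two theorems on Drinfeld's graded Lie algebra $\grt_1$~\cite{Dr}.

\begin{thm}\label{thmDD}\leavevmode
\begin{enumerate}
\item \textup{(Furusho~\cite{Fu})} For $w\geq 3$, the space $\mathfrak{p}_w$ is the weight $w$ part of $\grt_1$.
\item \textup{(Deligne--Drinfeld conjecture~\cite{OA,Wi})} The Lie algebra $\grt_1$ over $\Q$ is free, with one generator in each odd weight $\geq 3$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thmupper}
For every $w$, we have $\dim\cS_w\leq d_w$.
\end{thm}

\begin{proof}
By Propositions~\ref{propalgebra} and~\ref{proppentagon}, $\cS$ is a quotient of a polynomial algebra with $\dim\mathfrak{p}_w$ generators in each degree $w\geq 2$. Clearly $\dim\mathfrak{p}_2\leq 1$. By Theorem~\ref{thmDD} and the Poincar\'e--Birkhoff--Witt theorem, the Hilbert series of $\cS$ is bounded termwise by
$$\frac{1}{1-t^2}\cdot\frac{1}{1-t^3-t^5-t^7-\cdots}=\frac{1}{1-t^2-t^3}\ .$$
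\end{proof}

\section{The relative cohomology is the motive of multiple zeta values}

We prove that the bound of Theorem~\ref{thmupper} is attained, by showing that every motivic multiple zeta value is a motivic integral over an associahedron. Theorem A and its corollaries then follow.

\subsection{Motivic periods}

We refer to~\cite{DG,Br14} for the following facts. The Hodge realization of the category $\MT$ of mixed Tate motives over $\Z$ is fully faithful. The de Rham realization $V_{dR}$ of a motive $V$ is graded by the subspaces $F^w\cap W_{2w}$. It identifies $\MT$ with the category of representations of a group $G$, the semi-direct product of $\mathbb{G}_m$, which gives the grading, and a pro-unipotent group, whose Lie algebra lowers the degree.

A class $\omega\in V_{dR}$ and a Betti homology class $\sigma$ define a motivic period $[V,\sigma,\omega]^\fm$. It is compatible with morphisms of motives, and the map $\omega\mapsto[V,\sigma,\omega]^\fm$ is $G$-equivariant. Since $M(a)$ belongs to $\MT$~\cite{GM}, we can make the following definition.

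\begin{defi}[Motivic integration]
For $\omega\in M(a)_{dR}$, we set $\int^\fm\omega:=[M(a),\gamma,\omega]^\fm$.
\end{defi}

The maps $\delta^p$ are compatible with $\gamma$. So $\int^\fm$ factors through the de Rham version of $\cS$.

Let $U=\C\setminus\{0,1\}$, $e_0=dt/t$ and $e_1=dt/(1-t)$. A word $v=\eta_1\cdots\eta_w$ in $e_0,e_1$ is \emph{convergent} if it is empty, or if $\eta_1=e_1$ and $\eta_w=e_0$. Consider the motivic torsor of paths in $U$ between the standard tangential base points at $0$ and $1$. Let $C_w\in\MT$ consist of the functions of length at most $w$ on this torsor which are invariant under the local monodromy at both ends. The convergent words of length at most $w$ form a graded basis of $(C_w)_{dR}$, and they are evaluated on paths by iterated integration. If $\mathrm{dch}$ denotes the straight path, the motivic multiple zeta values are
$$\zeta^\fm(v):=[C_w,\mathrm{dch},v]^\fm\ .$$
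Those with $v$ of length $w$ span $\cH_w$.

\begin{thm}[\cite{Br12}]\label{thmbrown}
For every $w$, we have $\dim\cH_w=d_w$.
\end{thm}

\subsection{Iterated integrals on Brown's moduli spaces}

On $X(w+2)$, we write $(z_1,\ldots,z_{w+2})=(0,t_1,\ldots,t_w,1)$. The $t_i$ are regular functions, being forgetful maps to $X(3)$. By planarity, $t_l=0$ implies $t_i=0$ for $i\leq l$, and $t_l=1$ implies $t_i=1$ for $i\geq l$. For a convergent word $v$ of length $w$, we set
$$\omega_v:=\eta_1(t_1)\wedge\cdots\wedge\eta_w(t_w)\ .$$
The next proposition compares the two standard motivic lifts of a multiple zeta value. Comparisons of this kind go back to Goncharov~\cite{Go}, and we include a proof of the statement that we need.

\begin{prop}\label{propcompare}
Let $w\geq 1$. The forms $\omega_v$ are regular on $X(w+2)$. There is a morphism $\kappa_w:C_w\to M(w+2)$ in $\MT$ which sends each convergent word $v$ of length $w$ to the class of $\omega_v$, and whose transpose sends $\gamma$ to $\mathrm{dch}$. In particular, $\int^\fm\omega_v=\zeta^\fm(v)$.
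\end{prop}

\begin{proof}
For closed semi-algebraic subsets $Y_0,\ldots,Y_w$ of $Y$, we compute $H^\bullet(Y,\bigcup Y_i)$ with the total complex of cochains on the intersections of the $Y_i$.

\smallskip\noindent\emph{The map in Betti cohomology.} Let $\Delta_0,\Delta_1\subset U$ be the closed punctured discs of radius $1/3$ around $0$ and $1$. Let $Z=\Delta_0\times U^w\times\Delta_1$, with coordinates $t_0,\ldots,t_{w+1}$, and let $Z_i=\{t_i=t_{i+1}\}$. A path $\rho$ from $t_0$ to $t_{w+1}$ defines a relative cycle
$$\sigma_\rho=\{(\rho(s_1),\ldots,\rho(s_w))\ :\ s_1\leq\cdots\leq s_w\}$$
in a fibre of $Z\to\Delta_0\times\Delta_1$. By Beilinson's theorem~\cite[Proposition 3.4]{DG}, the relative cohomology of the fibre vanishes below degree $w$. In degree $w$, these cycles identify it with the functions of length at most $w$ on paths. Taking monodromy invariants gives
$$H^w\Big(Z,\bigcup Z_i\Big)=(C_w)_B\ .$$

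In $X=X(w+2)$, let $Y_0=\{|t_1|\leq 1/3\}$, $Y_w=\{|1-t_w|\leq 1/3\}$, and $Y_i=\{t_i=t_{i+1}\}$ for $0<i<w$. Shrinking $Y_0$ to $\{t_1=0\}$ and $Y_w$ to $\{t_w=1\}$ gives a cover of $\partial X$. On $X^\circ=\{t_1\neq 0,\ t_w\neq 1\}$, all the $t_i$ lie in $U$. We map $X^\circ$ to $Z$ by letting $t_0$ and $t_{w+1}$ be the radial retractions of $t_1$ to $\Delta_0$ and of $t_w$ to $\Delta_1$. This sends $Y_i\cap X^\circ$ into $Z_i$. Using excision, we define
$$\kappa_w:H^w\Big(Z,\bigcup Z_i\Big)\to H^w\Big(X^\circ,X^\circ\cap\bigcup Y_i\Big)\cong H^w\Big(X,\bigcup Y_i\Big)\to H^w(X,\partial)\ .$$
Its transpose sends $\gamma$ to the cycle of the segment $[1/3,2/3]$, that is to $\mathrm{dch}$.

\smallskip\noindent\emph{Words of length $w$.} For $0\leq i\leq j\leq w$, consider on $\{t_0=\cdots=t_i,\ t_{j+1}=\cdots=t_{w+1}\}\subset Z$ the form
$$\theta_{ij}:=\Big(\int_0^{t_i}\eta_1\cdots\eta_i\Big)\ \eta_{i+1}(t_{i+1})\wedge\cdots\wedge\eta_j(t_j)\ \Big(\int_{t_{j+1}}^1\eta_{j+1}\cdots\eta_w\Big)\ .$$
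Thus $\theta_{0w}=\omega_v$. Since $v$ is convergent, the two iterated integrals are holomorphic on the full discs. They are divisible by $t_i$ if $i>0$, and by $1-t_{j+1}$ if $j<w$.

The form $d\theta_{ij}$ is a signed sum of the restrictions of $\theta_{i-1,j}$ and $\theta_{i,j+1}$, and $\theta_{ij}$ restricts to zero on $Z_l$ for $i<l<j$. So the $\theta_{ij}$, with suitable signs, form a cocycle of the total complex. Its value on $\sigma_\rho$ does not change when the endpoints of $\rho$ move radially to distance $s$ from $0$ and $1$. As $s\to 0$, the terms other than $\theta_{0w}$ are $O(s|\log s|^w)$. The value is therefore the iterated integral of $v$ from $0$ to $1$, and the cocycle represents $v$.

Now pull the $\theta_{ij}$ back to $X$. Their only possible poles are logarithmic, along divisors on which $t_l\in\{0,1\}$ for some $i<l\leq j$. Consider a divisor on which $t_l=0$. If $i>0$, then the factor $t_i$ vanishes on it. If $i=0$, we write $\eta_1(t_1)=\frac{t_1}{1-t_1}\,d\log t_1$, and the factor $t_1$ vanishes on it. A logarithmic form times a function vanishing on the divisor is regular there, and restricts to zero. The divisors on which $t_l=1$ are treated symmetrically.

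So the cocycle extends to the pair $(X,\bigcup Y_i)$. The same remark shows that $\theta_{ij}$ restricts to zero on $\{t_i=0\}$ if $i>0$, and on $\{t_{j+1}=1\}$ if $j<w$. After shrinking $Y_0$ and $Y_w$, only $\omega_v$ remains, and $\kappa_w(v)=[\omega_v]$. This class has degree $w$, because $\omega_v$ is a logarithmic $w$-form on $\Mbar_{0,w+3}$.

\smallskip\noindent\emph{Shorter words.} For $w=1$, the source and the target of $\kappa_w$ are both $\Q(0)$. For $w\geq 2$, the inclusion $C_{w-1}\subset C_w$ is, up to sign, the coboundary along $Z_1$. The set $Y_1$ consists of one ear divisor and of divisors contained in the other members of the cover of $\partial X$. By naturality of the coboundary and excision, $\kappa_w$ restricts on $C_{w-1}$ to $\pm\,\delta^2\circ\kappa_{w-1}$, where $\delta^2$ is the map of that ear.

By induction, $\kappa_w$ preserves the de Rham gradings, and hence the weight and Hodge filtrations. It is therefore a morphism of mixed Hodge structures, and so a morphism in $\MT$.
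\end{proof}

\subsection{Proof of the main result}

\begin{thm}\label{thmstable}
For every $w$, motivic integration induces an isomorphism $\cS_w\cong\cH_w$.
\end{thm}

\begin{proof}
The case $w=0$ is clear. For $w\geq 1$, the image of $\cS_w$ contains $\cH_w$ by Proposition~\ref{propcompare}. The space $\cH_w$ has dimension $d_w$ by Theorem~\ref{thmbrown}, and $\dim\cS_w\leq d_w$ by Theorem~\ref{thmupper}.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Theorem B, the map $(M_n)_w\to\cS_w$ is bijective for $w\leq n-4$ and surjective for $w=n-3$. By Theorem~\ref{thmstable}, $\int^\fm$ is thus a $G$-equivariant surjection $(M_n)_{dR}\to\cH_{\leq n-3}$. Its kernel $K$ is concentrated in degree $n-3$, so it is a sum of $\beta_n-d_{n-3}$ copies of $\Q(3-n)$. Choose a complement of $K$ in degree $n-3$, and add to it all the pieces of lower degree. The resulting graded subspace is stable under $G$, and it maps isomorphically onto $\cH_{\leq n-3}$.
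\end{proof}

\begin{ex}
Corollaries~\ref{coroseries} and~\ref{corovanish} and the Betti numbers in~\cite{BB} give
$$N(y)=q^2y^4+q^3(4y^5+4y^6)+q^4(22y^6+48y^7+27y^8)+O(q^5)\ .$$
Since $d_3=1$, the differential $N_3(5)\to N_3(6)$ has rank $3$. By Theorem~\ref{thmall}, the cohomology of $(\Md_{0,7},\partial)$ consists of $H^3\cong\Q(-3)$ and $H^4\cong\mathbf{H}_{\leq 4}\oplus\Q(-4)^{\oplus 21}$.
\end{ex}

\begin{rem}
In degrees $k<n-3$, Theorem~\ref{thmall} reduces the relative cohomology to the finite complexes $N_w$. We do not have a closed formula for their higher cohomology.
\end{rem}

\subsection{Consequences for period integrals}

All the forms below are algebraic and defined over $\Q$. We say that a form \emph{vanishes on} a divisor if its pullback to every irreducible component is zero. On a smooth affine variety, the regular forms vanishing on a simple normal crossing divisor compute the relative de Rham cohomology.

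\begin{coro}\label{corostokes}
Let $\omega$ be a regular $(n-3)$-form on $\Md_{0,n}$, and embed $\Md_{0,n}$ into $\Md_{0,n+1}$ as the divisor of an ear $e$. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\int^\fm\omega=0$;
\item $\omega$ is the restriction of a closed regular $(n-3)$-form on $\Md_{0,n+1}$ which vanishes on $\Lambda_e$.
\end{enumerate}
If $\omega$ is exact, they are also equivalent to:
\begin{enumerate}
\item[(iii)] $\omega=d\eta$ for a regular form $\eta$ on $\Md_{0,n}$ which vanishes on $\partial\Md_{0,n}$.
\end{enumerate}
\end{coro}

\begin{proof}
By Theorem A, $\int^\fm$ is injective on $W_{2n-6}M_{n+1}$. So (i) holds if and only if the coboundary of $[\omega]$ in $M_{n+1}$ is zero. By (\ref{eqtriple}), this means that some closed form $\xi$ vanishing on $\Lambda_e$ restricts to $\omega+d\eta$, where $\eta$ vanishes on $\partial\Md_{0,n}$. Since $\Md_{0,n+1}$ is affine, $\eta$ extends to a form $\widetilde\eta$ vanishing on $\Lambda_e$. Replacing $\xi$ by $\xi-d\widetilde\eta$ shows that the condition is equivalent to (ii).

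If $\omega$ is exact, then $[\omega]$ lies in the kernel of $M_n\to H^{n-3}(\Md_{0,n})$. This kernel is $W_{2n-8}M_n$, on which $\int^\fm$ is injective. So (i) means that $[\omega]=0$, which is (iii).
\end{proof}

Grothendieck's period conjecture for multiple zeta values asserts that the evaluation map $\cH\to\mathbb{R}$ is injective. It remains open, but it can now be stated without motives.

\begin{coro}\label{coroperiod}
The period conjecture for multiple zeta values is equivalent to the following statement: for every $n$, an exact regular $(n-3)$-form on $\Md_{0,n}$ whose integral over the associahedron is zero has a regular primitive which vanishes on $\partial\Md_{0,n}$.
\end{coro}

\begin{proof}
The statement says that numerical integration is injective on $W_{2n-8}(M_n)_{dR}$. By Theorem A, $\int^\fm$ identifies this space with $\cH_{\leq n-4}$, and numerical integration with the evaluation map.
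\end{proof}

\end{document}
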